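\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{L-space fillings of 3-manifolds with multiple boundary components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a 3-manifold bounded by any number of tori. We show that, away from the multislopes which raise the first Betti number, the rank of the Heegaard Floer homology of a Dehn filling of $M$ is piecewise multilinear on a grid controlled by the Thurston norm. There the L-space fillings form a locally finite union of closed rational boxes, and a box consists of L-spaces exactly when its vertices do. A filling which is a limit of L-space fillings is an L-space or contains a nonseparating sphere. We deduce an explicit large surgery threshold for every link in $S^3$, and an L-space gluing theorem for arbitrary torus decompositions.
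\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, connected, oriented 3-manifold bounded by tori $T_1,\dots,T_k$. Its Dehn fillings $M(\alpha)$ are indexed by the rational points $\alpha=(\alpha_1,\dots,\alpha_k)$ of the $k$-dimensional torus of multislopes. One would like to know which of them carry co-oriented taut foliations. Kalelkar and Roberts \cite{KR} showed that, when $M$ fibers with a fiber of positive genus, all fillings sufficiently close to the multislope of the fiber do. They asked how close is close enough.

An L-space has no such foliation \cite{OSgenus,Bo,KaR}, and the L-space conjecture \cite{BGW,Ju} predicts that for irreducible manifolds there is no other obstruction. The expected answer is therefore governed by the set
$$\cL(M)=\{\alpha : M(\alpha)\text{ is an L-space}\}.$$
For $k=1$, J.~Rasmussen and S.~Rasmussen \cite{RR} proved that this set is empty, a point, a closed interval with rational endpoints, or the complement of the longitude. For $k>1$ it has been studied for particular classes of links, such as L-space links \cite{Liu,GN}, algebraic and iterated torus links \cite{SR}, and two-bridge links \cite{SZ}. Massoni and Zung \cite{MZ} recently showed that the multislopes of foliations transverse to a fixed flow form a staircase with rational corners, which they call a ziggurat. As a step towards the L-space conjecture, they propose to show that the non-L-space surgeries on any link have the same structural properties.

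In this paper we establish such a staircase structure for every $M$. We assume that some filling of $M$ is a rational homology sphere, since otherwise $\cL(M)$ is empty. The fillings with $b_1>0$ are then the rational points of a hypersurface $\cH$, the \emph{homological locus}. A \emph{rational box} is a product of rational points and closed arcs with rational endpoints. The remaining terms are defined in Section~\ref{prelims}.

\begin{theorem}\label{Main}
There are a closed set $\cZ\subset\cH$ and a constant $C$ with the following properties.
\begin{enumerate}
\item Near each point outside $\cZ$, the closure of $\cL(M)$ is a finite union of rational boxes.
\item Each rational point of this closure lies in $\cL(M)$ or in $\cZ$. A rational multislope $\alpha$ lies in $\cZ$ if and only if $M(\alpha)$ contains a nonseparating sphere.
\item Let $B$ be a rational box at distance at least $\delta>0$ from $\cH$. Divide $B$ into cells by cutting each side at the rational slopes of length at most $C/\delta$. Then a rational point of $B$ lies in $\cL(M)$ if and only if all vertices of the smallest cell containing it do.
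\end{enumerate}
\end{theorem}

The constant depends only on the Thurston norm and the peripheral homology of $M$. Since $\HF$ is computable \cite{SW}, a finite calculation decides the L-space property for all the fillings in $B$ at once.

Theorem~\ref{Main} comes from a formula for the rank of Floer homology. Write $d(Y)$ for the rank of the totally twisted group $\HF$ of $Y$. For a rational homology sphere this is $\dim\HF(Y)$.

\begin{theorem}\label{Rank}
The function $\alpha\mapsto d(M(\alpha))$ extends to a continuous function on $\prod_iH_1(T_i;\R)$ which is a seminorm in each variable. This function is multilinear over each cell of Theorem~\ref{Main}(3).
\end{theorem}

Near the meridians of a link the cells can be written down.

\begin{corollary}\label{Large}
Let $K_1\cup\dots\cup K_k$ be any link in $S^3$. Let $x_i$ be the Thurston norm of the class dual to the $i$-th meridian, and put
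$$b_i=x_i+\sum_{j\ne i}|\operatorname{lk}(K_i,K_j)|.$$
Fix signs $\epsilon_i=\pm1$, and consider the surgeries $(p_i/q_i)$ with $q_i>0$ and $\epsilon_ip_i/q_i>b_i$ for all $i$. On these, $\dim\HF$ is a multilinear function of the vectors $(p_i,q_i)$. If one of them is an L-space, then all of them are.
\end{corollary}

For a knot of genus $g>0$ the threshold is $2g-1$, which is sharp \cite{OSrat}.

The next consequence says that the L-space property of a toroidal manifold can be read from the Dehn fillings of its pieces.

\begin{corollary}\label{Glue}
Let $Y$ be an irreducible rational homology sphere, cut into pieces along a nonempty family of disjoint, pairwise nonparallel, incompressible tori. Then $Y$ is not an L-space if and only if one can choose a real slope on each torus so that the multislope induced on every piece is a limit of non-L-space filling multislopes of that piece.
\end{corollary}

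For one torus this is the gluing theorem of Hanselman, Rasmussen and Watson \cite{HRW}. Boyer, Gordon and Hu \cite{BGH} have a gluing theorem for several tori, in which a multislope is tested by attaching twisted $I$-bundles over the Klein bottle. Local finiteness is what lets us use Dehn fillings instead.

Our main tool is the immersed curve formula of \cite{HRW} for one boundary component. We bound the directions in which that formula fails to be linear, uniformly over all fillings of the other components. The bound is in the spirit of the observation of Hedden \cite{He} and J.~Rasmussen \cite{Ra} that a knot of small genus in an L-space is Floer simple. The idea that twisted coefficients govern the growth of $\HF$ under repeated twisting is due to Hedden and Mark \cite{HM}.

These results concern the Floer theoretic side of the conjecture, and we construct no new foliations. We also do not identify the irrational points of $\cZ$, or prove an analogue of the box-convexity of \cite{MZ} near $\cZ$. In Section~\ref{Example} we show that corners can accumulate at $\cZ$ and that the order $1/\delta$ is optimal. We then give a class of links for which finitely many boxes suffice globally, and an explicit neighborhood of the multislope of a fiber which contains no L-space.

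\section{Preliminaries}\label{prelims}

This section sets up notation and records the results that we quote.

\subsection{Multislopes}

Put $V_i=H_1(T_i;\R)$, and declare an oriented integral basis of $V_i$ to be orthonormal. A \emph{slope} is a line in $V_i$. We represent a rational slope by a primitive integral vector $\beta$, and call $|\beta|$ its \emph{length}. A \emph{multislope} is a tuple $s=(s_1,\dots,s_k)$ of slopes. The distance between two multislopes is the largest angle between corresponding entries.

A proper closed arc of slopes is the image of a convex cone in $V_i$. A function on $\prod V_i$ is \emph{multilinear over} a box if it agrees with a multilinear function on the product of such cones.

Since $M$ has a rational homology sphere filling, $H_1(M;\R)$ has dimension $k$ and the map $\iota\colon\bigoplus V_i\to H_1(M;\R)$ is onto. Using an integral basis of $H_1(M;\R)$, put
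$$D(v_1,\dots,v_k)=|\operatorname{Tors}H_1(M)|\cdot\det(\iota v_1,\dots,\iota v_k).$$
This is a nonzero multilinear function. Its zero set in the torus of multislopes is $\cH=\cH(M)$. A filling $M(\alpha)$ is a rational homology sphere exactly when $D(\alpha)\ne0$, and then $|H_1(M(\alpha))|=|D(\alpha)|$. For $k=1$ the single point of $\cH$ is the \emph{longitude}.

\begin{lemma}\label{dense}
Rational points are dense in $\cH$.
\end{lemma}

\begin{proof}
Let $s\in\cH$. Choose a minimal set $J$ of indices such that $D$ is not identically zero when the entries outside $J$ are held at those of $s$. Pick $i\in J$, and perturb the entries in $J\setminus\{i\}$ slightly and generically. Then $D$ becomes a nonzero linear function of $v_i$, whose kernel is $s_i$ by minimality of $J$. This kernel varies continuously with the other entries, and is rational when they are.
\end{proof}

\subsection{The Thurston norm}

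Let $x_M$ be the Thurston norm on $H^1(M;\R)$ \cite{Th}. Suppose that $N$ is obtained by filling some boundary components of $M$, and that $\phi\in H^1(M;\R)$ vanishes on the filling slopes. Then $\phi$ extends to $N$, and capping off surfaces with disks gives
\begin{equation}\label{cap}
x_N(\phi)\le x_M(\phi).
\end{equation}

\begin{definition}
Let $s\notin\cH$ and choose unit vectors $u_j\in s_j$. Let $\phi_i\in H^1(M;\R)$ be the class with $\phi_i(u_i)=1$ and $\phi_i(u_j)=0$ for $j\ne i$. Put $h_i(s)=x_M(\phi_i)$.
\end{definition}

\begin{lemma}\label{height}
There is a constant $C$ such that $h_i(s)\le C/\delta$ whenever $s$ has distance at least $\delta$ from $\cH$.
\end{lemma}

\begin{proof}
Rotation of each $V_i$ through a right angle makes $\bigoplus V_i$ a Hermitian space, whose symplectic form is the intersection form. Both $\ker\iota$ and $\ell=\bigoplus s_i$ are Lagrangian. By the normal form for a pair of Lagrangians, $\ell$ has an orthonormal basis $w_1,\dots,w_k$ such that $\ker\iota$ is spanned by vectors $e^{\sqrt{-1}\theta_j}w_j$ with $|\theta_j|\le\pi/2$.

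Rotating all entries of $s$ through $\theta_j$ gives a point of $\cH$, so $|\theta_j|\ge\delta$. The functional $\phi_i\circ\iota$ vanishes on $\ker\iota$ and has norm one on $\ell$. Its norm is therefore at most $1/\sin\delta$. Finally, $x_M(\phi)$ is at most a constant multiple of the norm of $\phi\circ\iota$.
\end{proof}

\subsection{Heegaard Floer homology}

We work over $\F=\Z/2$. A rational homology sphere $Y$ has $\dim\HF(Y)\ge|H_1(Y)|$, and is an \emph{L-space} if equality holds.

For any closed $Y$, let $d(Y)$ be the dimension of $\HF(Y)$ with twisted coefficients in the fraction field of $\F[H_2(Y)]$. For an oriented link $P=P_1\cup\dots\cup P_m$ in $Y$, let $d(Y,P)$ be its dimension with coefficients in $\F(t_1,\dots,t_m)$, where $a\in H_2(Y)$ acts by $\prod t_j^{a\cdot P_j}$. Thus $d(Y,\emptyset)=\dim\HF(Y)$. If the $P_j$ span $H_1(Y;\Q)$, the second field is an extension of the first, and so $d(Y,P)=d(Y)$.

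The following theorem builds on work of Ni \cite{Ni2}.

\begin{theorem}[Alishahi--Lipshitz \cite{AL}]\label{sphere}
We have $d(Y)=0$ if and only if $Y$ contains a nonseparating sphere.
\end{theorem}

Now let $N$ have one torus boundary component. The surgery exact triangle \cite{OSprop} and induction in the Farey graph give
\begin{equation}\label{triangle}
\dim\HF(N(pa+qb))\le|p|\dim\HF(N(a))+|q|\dim\HF(N(b))
\end{equation}
for any integral basis $a,b$ and coprime $p,q$.

If $N(\beta)$ is a rational homology sphere, the knot Floer homology $\HFK$ of the core of the filling is relatively graded by $H_1(N)$. We use the adjunction inequality \cite{Ni1}: if this group is nonzero in two gradings which differ by $w$, then
\begin{equation}\label{adjunction}
|\phi(w)|\le x_N(\phi)+|\phi(\beta)|\qquad\text{for all }\phi\in H^1(N;\R).
\end{equation}

\subsection{Immersed curves}

Hanselman, Rasmussen and Watson associate to $N$ a finite collection of closed immersed curves, with local systems, in $\partial N$ minus a puncture. We draw their lifts in the plane, with punctures at the lattice points.

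To \emph{pull a curve tight} is to minimize its length, allowing it to touch the punctures but not to pass over them. The result is a closed polygon with corners at the puncture, or a straight closed geodesic, which we regard as a single edge. Each edge determines a class in $H_1(\partial N)$. Let $e_1,\dots,e_m$ be the nonzero classes obtained, each repeated according to the dimension of its local system.

\begin{theorem}[\cite{HRW,HRW2}]\label{curves}
Suppose that $b_1(N)=1$. Each curve is homologous in $\partial N$ to a multiple of the longitude. For any other rational slope $\beta$ the following hold.
\begin{enumerate}
\item $\dim\HF(N(\beta))=\sum_j|\beta\cdot e_j|$.
\item The punctures divide the lines of slope $\beta$ through them into arcs. Put the curves in minimal position with respect to these arcs. Then the intersection points, taken modulo the lattice and with multiplicity, form a homogeneous basis for $\HFK$ of the core of $N(\beta)$. If one lift of a curve meets two arcs which differ by the translation $n\beta$, the corresponding gradings differ by $\pm n\beta\in H_1(N)$.
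\end{enumerate}
\end{theorem}

For any $M$, let $\cL^\circ(M)$ be the set of real multislopes having a neighborhood whose rational points all lie in $\cL(M)$. Its complement is the set of limits of non-L-space multislopes. By Lemma~\ref{dense}, $\cL^\circ(M)$ is disjoint from $\cH$. For one boundary component, the complement of $\cL^\circ(N)$ is the longitude, a closed arc with rational endpoints, or the whole circle \cite{RR}.

\begin{theorem}[\cite{HRW}]\label{twopieces}
Let $N_1$ and $N_2$ be irreducible manifolds, each bounded by one incompressible torus. Their union along the boundary is an L-space if and only if every slope lies in $\cL^\circ(N_1)\cup\cL^\circ(N_2)$.
\end{theorem}

\section{Main Theorem}

\begin{definition}
A $k$-dimensional box is \emph{clear} if its interior misses $\cH$, and every rational point $\alpha$ of its interior satisfies $|\alpha_i|>h_i(\alpha)$ for all $i$.
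\end{definition}

The results of the introduction will follow from the next statement.

\begin{theorem}\label{detailed}
There is a continuous function $f\colon V_1\times\dots\times V_k\to\R$ such that
\begin{itemize}
\item[(a)] $f$ is a seminorm in each variable;
\item[(b)] $f(\alpha)=d(M(\alpha))$ for every tuple $\alpha$ of primitive integral vectors;
\item[(c)] $f$ is multilinear over every clear box.
\end{itemize}
\end{theorem}

The proof occupies five lemmas. Lemma~\ref{edges} bounds the edge directions for one boundary component. Lemma~\ref{extend} constructs $f$ from the rational homology sphere fillings and proves (a). Lemmas~\ref{growth} and~\ref{values} prove (b), and Lemma~\ref{linear} proves (c).

\begin{lemma}\label{edges}
Let $N$ have one torus boundary component and $b_1(N)=1$, and let $0\ne\phi\in H^1(N;\R)$. If a primitive vector $\beta$ is parallel to one of the edges $e_j$, then $|\phi(\beta)|\le x_N(\phi)$.
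\end{lemma}

\begin{proof}
Suppose that $|\phi(\beta)|>x_N(\phi)$. Then $\beta$ is not the longitude. Draw it vertically, and consider a lift of one curve, in minimal position with respect to the vertical arcs. If it meets two arcs which are $n$ steps apart on one vertical line, then Theorem~\ref{curves}(2) and \eqref{adjunction} give
$$n|\phi(\beta)|\le x_N(\phi)+|\phi(\beta)|<2|\phi(\beta)|.$$
So on each vertical line the lift meets at most two arcs, and if it meets two they are adjacent.

Divide the sequence of its crossings into maximal runs of consecutive crossings with the same line. By minimal position, consecutive crossings in a run lie on different arcs. Hence a run of length at least two alternates between the two arcs at a single puncture $z$. A curve with no crossings has class a multiple of $\beta$ and of the longitude, so is null-homotopic. A curve with only one run circles one puncture. Neither contributes an edge, so we may disregard them.

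To pull the curve tight, choose a point on the closure of each arc that it crosses, join consecutive points by straight segments, and minimize the total length over a period. A segment joining two different runs crosses a vertical strip, so is not vertical.

Consider a run of length at least two, and let $a$ and $b$ be the chosen points just before and after it. These lie off the vertical line through $z$. The polygon passes through $z$ on its way from $a$ to $b$, so this part has length at least $|a-z|+|z-b|$. Equality holds exactly when every point chosen for the run is $z$. Thus the tight curve has no vertical segment of positive length, and no edge is parallel to $\beta$.
\end{proof}

\begin{lemma}\label{extend}
There is a unique continuous function $f$ which is a seminorm in each variable and satisfies $f(\alpha)=\dim\HF(M(\alpha))$ for all tuples of primitive vectors with $D(\alpha)\ne0$.
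\end{lemma}

\begin{proof}
Let $G$ be the dense set of tuples of rational vectors at which $D\ne0$. Define $f$ on $G$ by
$$f(c_1\alpha_1,\dots,c_k\alpha_k)=|c_1\cdots c_k|\dim\HF(M(\alpha)),$$
where the $\alpha_i$ are primitive. Applying \eqref{triangle} on each torus gives a constant $A$ with $f(v)\le A\prod|v_i|$ on $G$.

Fix $v\in G$ and let the $i$-th entry vary. Filling the other tori gives a manifold with $b_1=1$. By Theorem~\ref{curves}(1), $f$ agrees on this part of $G$ with a seminorm on $V_i$. By continuity, the seminorm obeys the same upper bound on all of $V_i$. Hence, if $v,w\in G$ differ only in the $i$-th entry and all entries have length less than $R$, then
$$|f(v)-f(w)|\le AR^{k-1}|v_i-w_i|.$$

Now take any $v,w\in G$ with entries of length less than $R$. Choose a rational tuple $u$, arbitrarily close to $v$, such that all the tuples
$$(u_1,\dots,u_j,v_{j+1},\dots,v_k),\qquad(u_1,\dots,u_j,w_{j+1},\dots,w_k)$$
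lie in $G$. This is possible because each condition is the nonvanishing of a nonzero polynomial in $u$. Passing from $v$ to $u$ to $w$ one entry at a time, and letting $u\to v$, we obtain
$$|f(v)-f(w)|\le AR^{k-1}\sum_i|v_i-w_i|.$$
So $f$ has a unique continuous extension. It is a seminorm in the $i$-th variable for a dense set of values of the others, and therefore for all values.
\end{proof}

\begin{lemma}\label{growth}
Let $N$ have one torus boundary component, let $P$ be an oriented link in its interior, and let $\alpha$ be a primitive vector. Let $P'$ be the core of the filling $N(\alpha)$. For a suitable $\mu$ with $\alpha\cdot\mu=\pm1$,
$$d(N(n\alpha+\mu),P)=n\,d(N(\alpha),P\cup P')+O(1)\qquad\text{as }n\to\infty.$$
\end{lemma}

\begin{proof}
We use the twisted pairing theorem of bordered Floer homology and the standard modules of solid tori \cite{LOT}. Let $\K$ be the coefficient field associated with $P$. Let $A=A_0\oplus A_1$ be the module $\widehat{CFA}(N)$ with these coefficients, split by idempotents. We compute it from an admissible diagram, so that it is finite dimensional and bounded.

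Parametrize $\partial N$ so that the solid torus with meridian $\alpha$ has a type $D$ structure with one generator $y$. With coefficients twisted by the core, $\delta y=t\rho_{23}\otimes y$. So $d(N(\alpha),P\cup P')$ is the rank of the homology of the free $\K[t]$-module $A_1[t]$ with differential
$$\partial a=\sum_{j\ge0}t^j\,m_{j+1}(a,\rho_{23},\dots,\rho_{23}).$$

For the appropriate $\mu$, the solid torus with meridian $n\alpha+\mu$ has generators $z,y_1,\dots,y_n$, with
$$\delta z=\rho_3\otimes y_1+\rho_1\otimes y_n,\qquad\delta y_j=\rho_{23}\otimes y_{j+1}\ \ (j<n),\qquad\delta y_n=0.$$
In its box tensor product with $A$, the $y_j$ span a subcomplex isomorphic to $A_1[t]/(t^n)$. The quotient has dimension $\dim A_0$, independent of $n$. By the universal coefficient theorem over $\K[t]$, each free summand of $H_*(A_1[t])$ contributes $n$ to the dimension of the homology of the subcomplex. The torsion summands contribute a bounded amount.
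\end{proof}

\begin{lemma}\label{values}
We have $f(\alpha)=d(M(\alpha))$ for every tuple $\alpha$ of primitive vectors.
\end{lemma}

\begin{proof}
Let $P_i$ be the core of the filling along $\alpha_i$. We prove the following by downward induction on $j$. If $\gamma_1,\dots,\gamma_j$ are primitive and $D(\gamma_1,\dots,\gamma_j,\cdot,\dots,\cdot)$ is not identically zero, then $\beta=(\gamma_1,\dots,\gamma_j,\alpha_{j+1},\dots,\alpha_k)$ satisfies
$$f(\beta)=d(M(\beta),P_{j+1}\cup\dots\cup P_k).$$

For $j=k$ this is the definition of $f$. Assume it for $j$, and let $\gamma_1,\dots,\gamma_{j-1}$ satisfy the hypothesis. Fill every torus except $T_j$, and take $\mu$ from Lemma~\ref{growth}. Since $\alpha_j$ and $\mu$ span $V_j$, the vector $\gamma_j=n\alpha_j+\mu$ satisfies the hypothesis for all but at most one $n$. Divide the resulting identity by $n$ and let $n\to\infty$. Homogeneity and continuity of $f$ on the left, and Lemma~\ref{growth} on the right, give the statement for $j-1$.

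For $j=0$ we obtain $f(\alpha)=d(M(\alpha),P_1\cup\dots\cup P_k)$. The cores span $H_1(M(\alpha);\Q)$ because $\iota$ is onto, so this equals $d(M(\alpha))$.
\end{proof}

\begin{lemma}\label{linear}
The function $f$ is multilinear over every clear box $I_1\times\dots\times I_k$.
\end{lemma}

\begin{proof}
Fix $i$, and for $j\ne i$ fix rational slopes $\alpha_j$ in the interior of $I_j$. Filling along them gives a manifold $N$ with $b_1(N)=1$. As a function of the $i$-th variable, $f$ is $\sum_l|v\cdot e_l|$, where the $e_l$ are the edges for $N$.

Suppose that an edge is parallel to a primitive vector $\alpha_i$ whose slope is in the interior of $I_i$. Let $\phi_i$ be the class which defines $h_i(\alpha)$. Lemma~\ref{edges} and \eqref{cap} give
$$|\alpha_i|=|\phi_i(\alpha_i)|\le x_N(\phi_i)\le x_M(\phi_i)=h_i(\alpha),$$
which is impossible in a clear box. So no $v\cdot e_l$ changes sign on the cone over $I_i$, and $f$ is linear there.

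By continuity, $f$ is linear in the $i$-th variable for all values of the other variables in their closed cones. Expanding each variable in the two boundary rays of its cone exhibits $f$ as a multilinear function.
\end{proof}

This completes the proof of Theorem~\ref{detailed}. Define the \emph{excess}
$$E=f-|D|.$$
It is continuous. It is nonnegative at rational homology sphere fillings, and hence everywhere. A rational multislope outside $\cH$ lies in $\cL(M)$ exactly when $E$ vanishes there. Over a clear box $D$ does not change sign, so $E$ is multilinear.

\begin{proof}[Proof of Theorems~\ref{Main} and~\ref{Rank}]
Take $C$ from Lemma~\ref{height}. Then the $k$-dimensional cells in Theorem~\ref{Main}(3) are clear. After doubling $C$, the cells of a box of lower dimension are faces of clear boxes, since the box can be thickened slightly. Theorem~\ref{Rank} now follows from Theorem~\ref{detailed}.

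Let $\alpha$ be a rational point of $B$, and consider the smallest cell containing it. Each $\alpha_i$ is a combination, with strictly positive coefficients, of vectors representing the endpoints of the $i$-th side of that cell. By multilinearity, $E(\alpha)$ is a strictly positive combination of the values of $E$ at the vertices. These values are nonnegative, so $E(\alpha)=0$ if and only if all of them vanish. This proves (3).

Let $\cZ$ be the set of multislopes at which $f$ vanishes. It is closed, and lies in $\cH$ since $f\ge|D|$. Near a point outside $\cH$, statement (1) follows from (3). At a point of $\cH\setminus\cZ$ we have $E>0$, so a neighborhood misses $\cL(M)$. This proves (1).

Finally, $E$ vanishes on the closure of $\cL(M)$. A rational point of the closure is therefore in $\cL(M)$ if $D\ne0$, and in $\cZ$ if $D=0$. The description of the rational points of $\cZ$ follows from Theorems~\ref{detailed}(b) and~\ref{sphere}.
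\end{proof}

\begin{proof}[Proof of Corollary~\ref{Large}]
We claim that the box $\epsilon_jr_j\in[b_j,\infty]$, $1\le j\le k$, is clear. For an interior point $(r_j)$, let $\Lambda$ be the matrix with diagonal entries $r_j$ and the linking numbers off the diagonal. It is strictly diagonally dominant, so the point is not in $\cH$.

Suppose that the point is rational, with $\alpha_j=p_j\mu_j+q_j\lambda_j$ in meridian-longitude coordinates. Let $\phi$ take the value $1$ on $\alpha_i$ and $0$ on the other $\alpha_j$, so that $x_M(\phi)=h_i(\alpha)/|\alpha_i|$. Put $y_j=\phi(\mu_j)$. Then $\phi(\alpha_j)=q_j(\Lambda y)_j$ and $y\ne0$. Hence
$$x_M(\phi)\le\sum_jx_j|y_j|<\sum_j\Bigl(|r_j|-\sum_{l\ne j}|\operatorname{lk}(K_j,K_l)|\Bigr)|y_j|\le\sum_j|(\Lambda y)_j|=\frac1{q_i}\le1.$$
This proves the claim. So $f$ and $E$ are multilinear over the box. As above, if $E$ vanishes at one interior point, then it vanishes at every vertex and hence identically.
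\end{proof}

For Corollary~\ref{Glue} we need the effect on $\cL^\circ$ of attaching one piece.

\begin{lemma}\label{attach}
Let $M$ and $N$ be irreducible and bounded by incompressible tori. Suppose that $\partial N$ is connected, that $\partial M$ is not, and that $M\ne T^2\times I$. Let $W$ be obtained by gluing $N$ to the last boundary torus of $M$, and let $I$ be the complement of $\cL^\circ(N)$. Then
$$s\in\cL^\circ(W)\quad\Longleftrightarrow\quad\{s\}\times I\subset\cL^\circ(M).$$
\end{lemma}

\begin{proof}
If $M$ or $N$ has no rational homology sphere filling, neither condition can hold. So assume that both have one, and let $\lambda\in I$ be the longitude of $N$. By Mayer--Vietoris, $s\in\cH(W)$ if and only if $(s,\lambda)\in\cH(M)$. If this happens for all $s$, then again neither condition can hold.

Call a rational multislope $\alpha$ of $W$ \emph{generic} if the partial filling $M(\alpha,\cdot)$ is irreducible with incompressible boundary. Generic multislopes are dense. Indeed, the hyperbolic JSJ pieces of $M$ remain hyperbolic after long fillings \cite{Thnotes}. The Seifert pieces being filled keep bases of negative orbifold Euler characteristic if the new singular fibers have large order. For generic $\alpha$, Theorem~\ref{twopieces} gives
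\begin{equation}\label{generic}
\alpha\in\cL(W)\quad\Longleftrightarrow\quad I\subset\cL^\circ(M(\alpha,\cdot)).
\end{equation}

Suppose that $\{s\}\times I\subset\cL^\circ(M)$. By compactness, $U\times I\subset\cL^\circ(M)$ for some open neighborhood $U$ of $s$. Then $U$ misses $\cH(W)$, and its generic points lie in $\cL(W)$ by \eqref{generic}. By Theorem~\ref{Main}(2), so do all its rational points.

Conversely, let $s\in\cL^\circ(W)$ and $t\in I$. By \eqref{generic}, $I\subset\cL^\circ(M(\alpha,\cdot))$ for all generic $\alpha$ near $s$.

We first show that $(s,t)\notin\cH(M)$. Since $(s,\lambda)\notin\cH(M)$, each $s'$ near $s$ has a unique slope $\tau(s')$ with $(s',\tau(s'))\in\cH(M)$. The function $\tau$ is continuous and avoids $I$ at generic points. Suppose that $\tau(s)=t$. Then $\tau$ is not constant near $s$, so the multilinear function $D(\cdot,t)$ is nonzero. It vanishes at $s$, and therefore takes both signs arbitrarily near $s$. Thus $\tau$ takes values on both sides of $t$. But $t\ne\lambda$, so $I$ is a nondegenerate arc. It follows that $\tau$ maps a nonempty open set near $s$ into $I$, a contradiction.

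We may therefore subdivide a neighborhood of $(s,t)$ as in Theorem~\ref{Main}(3). Let $B'\times J$ be any top-dimensional cell containing $(s,t)$. Choose a generic $\alpha$ near $s$ in the interior of $B'$. Since $t\in\cL^\circ(M(\alpha,\cdot))$, some rational $\beta$ in the interior of $J$ has $(\alpha,\beta)\in\cL(M)$. Hence all rational points of the cell lie in $\cL(M)$. These cells cover a neighborhood of $(s,t)$, so $(s,t)\in\cL^\circ(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Glue}]
The dual graph of the decomposition is a tree, and we induct on its number of vertices. For two vertices the statement is Theorem~\ref{twopieces}. Otherwise let $N$ be a leaf and $M$ its neighbor, and replace them by $W=M\cup N$. By Lemma~\ref{attach}, $s\notin\cL^\circ(W)$ if and only if some slope $t$ satisfies $t\notin\cL^\circ(N)$ and $(s,t)\notin\cL^\circ(M)$. So the required slopes exist for the smaller tree exactly when they exist for the original one.
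\end{proof}

\section{Examples}\label{Example}

\subsection{Accumulating corners}

Let $M$ be the product of a pair of pants with a circle. Consider its Seifert fibered fillings $M(-1;r_1,r_2,r_3)$ with $0<r_i<1$. Here $\cH$ is the plane $r_1+r_2+r_3=1$. By \cite{JN,Na,LS}, such a filling fails to be an L-space exactly when there are coprime integers $0<a<m$ such that, after reordering,
$$r_1<\frac am,\qquad r_2<\frac{m-a}m,\qquad r_3<\frac1m.$$

For $n\ge3$ let $\sigma_n=(1/n,1/n,(n-1)/n)$. This is an L-space multislope. Indeed, the first two inequalities require $r_1+r_2<1$, which leaves $r_3=(n-1)/n>1/2$. On the other hand, every triple which is strictly smaller than $\sigma_n$ in all entries gives a non-L-space.

So $\sigma_n$ cannot be interior to a three-dimensional cell. One of its entries must be a cutting slope, and each has length at least $n$. Since $\sigma_n$ lies within $O(1/n)$ of $\cH$, the order $1/\delta$ in Theorem~\ref{Main}(3) cannot be improved. The points $\sigma_n$ converge to $(0,0,1)$, whose filling is $S^1\times S^2$. At this point of $\cZ$, local finiteness fails.

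\subsection{Links with vanishing linking numbers}

Let $M$ be the exterior of a link in $S^3$ whose linking numbers are all zero. Suppose that no surgery on the link contains a nonseparating sphere. Then $\cL(M)$ is the set of rational points of \emph{finitely many} rational boxes.

By Theorem~\ref{Main} and compactness, it suffices to show that $\cZ$ is empty. The class dual to the $i$-th meridian vanishes on all the other tori. The proof of Lemma~\ref{linear} therefore shows that, for all values of the other variables, $f$ is locally linear in $v_i$ away from the slopes $p/q$ with $|p|\le x_i$. These slopes accumulate only at $0$.

Suppose that $f(s)=0$ and that $s_i$ is irrational. Near $s_i$, the function $f$ is linear and nonnegative in $v_i$, so it vanishes there. We may thus replace $s_i$ by a rational slope. Doing this for each $i$ produces a rational point of $\cZ$, contrary to hypothesis.

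\subsection{Surface bundles}

Finally, let $M$ be the mapping torus of a surface of positive genus, with monodromy fixing the $k$ boundary components pointwise. Let $\lambda_i$ be the boundary curves of the fiber and $\mu_i$ the meridians of the open book. For $J\subset\{1,\dots,k\}$, let $Y_J$ be the filling along $\mu_j$ for $j\in J$ and along $\lambda_j$ otherwise. For nonempty $J$, this is the open book obtained by capping off the boundary components outside $J$. Put
$$A=\max_{J\ne\emptyset}\dim\HF(Y_J).$$

The closed bundle $Y_\emptyset$ is irreducible and has $b_1>0$, so $E(\lambda_1,\dots,\lambda_k)\ge1$. Both $f$ and $|D|$ are seminorms in each variable, and $|D|\le f$. Changing one entry at a time gives
$$E(\lambda_1+r_1\mu_1,\dots,\lambda_k+r_k\mu_k)\ \ge\ 1-2\sum_{J\ne\emptyset}d(Y_J)\prod_{j\in J}|r_j|.$$
Since $d(Y_J)\le A$, the right side is at least $1-2A(e^{1/(3A)}-1)>0$ whenever
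$$|r_j|\le\frac1{3kA}\qquad\text{for all }j.$$

No filling in this box is an L-space, so the L-space conjecture predicts a taut foliation on each irreducible one. We do not know whether the dependence on $A$ is necessary. The examples of Baldwin and Etnyre \cite{BE} rule out a uniform neighborhood in which the contact structure of the open book is a deformation of a taut foliation. That statement does not by itself produce L-spaces.

\end{document}
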